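\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\theoremstyle{definition}
\newtheorem{ex}[prop]{Example}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\cH}{\mathcal H}
\newcommand{\cN}{\mathcal N}
\newcommand{\norm}[1]{\lVert#1\rVert}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\Div}{Div}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\sgn}{sgn}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}
\title{A local index formula without hypoellipticity}
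\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove an asymptotic index formula for every square system of pseudodifferential operators whose principal symbol has a determinant with zeros of finite order. On a manifold of dimension $n$, the number of approximate solutions of frequency $1/h$, minus the same number for the adjoint, is $O(h^{1-n})$. Its distribution in phase space is given by the divisor of the determinant. The characteristic set may be singular, the multiplicities may vary, and the lower order terms are arbitrary. We deduce a necessary condition for local solvability, and one for hypoellipticity, for all such systems.
\end{abstract}

\tableofcontents

\section*{Introduction}
Consider a differential operator $D$ between two vector bundles of the same rank over a closed manifold of dimension $n$. An index theorem computes $\dim\ker D-\dim\ker D^*$ from a symbol of $D$. This was done for elliptic operators by Atiyah and Singer \cite{AS}, for Toeplitz operators by Boutet de Monvel \cite{BdM}, for hypoelliptic operators on contact manifolds by van Erp \cite{vE}, and for all $*$-maximally hypoelliptic operators by Mohsen \cite{Mo}. Each of these theorems starts from a calculus in which $D$ has a parametrix.

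Many operators have no parametrix. Lewy's operator, for instance, has an infinite dimensional kernel and cokernel. One can still count solutions of frequency about $1/h$ and ask for the leading term of the difference as $h\to0$. Such questions have been accessible through normal forms when the characteristic set is a symplectic submanifold and either the characteristics are simple or the lower order terms satisfy vanishing conditions, see Duistermaat and Sj\"ostrand \cite{DuSj}, Sj\"ostrand \cite{Sj}, and Boutet de Monvel and Guillemin \cite{BG}.

In this article we only assume that the determinant $q$ of the principal symbol has no zero of infinite order. This holds for every differential operator which has a non-characteristic direction at each point. Theorem \ref{thm:A}, our main result, says that the index localised by a test function $\chi$ on $T^*M\setminus0$ is
\[
\frac{1}{(2\pi h)^{n-1}}\Big(\frac1{2\pi}\int_{T^*M}\{\chi,\arg q\}+o(1)\Big),
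\]
provided the zero set of $q$ has vanishing $(2n-1)$-dimensional measure. Without this proviso, every limit of the normalised index is given by the same formula, with $d\arg q$ corrected by a measure carried by the zero set.

An index of the wrong sign prevents solvability. This gives Theorem \ref{thm:B}, a necessary condition for local solvability of all these systems. For scalar operators of principal type, solvability is governed by condition $(\Psi)$ of Nirenberg and Treves \cite{NT}. Its necessity is due to Moyer and H\"ormander \cite[Section 26.4]{Ho} and its sufficiency to Dencker \cite{De1}, who also treated systems of principal type with constant characteristics \cite{De2}. Cardoso and Treves \cite{CT} proved non-solvability, for all lower order terms, for a class of operators with double characteristics; see also \cite{CZ}. The idea of expressing $(\Psi)$ by winding numbers is due to Moyer and was pursued by Sj\"ostrand \cite{Sj} and Treves \cite{Tr}. Our condition is of this kind, and it allows any variation of the multiplicities.

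The closest earlier work is that of Melin and Sj\"ostrand \cite{MS}. To bound determinants of analytic operators from above, they studied $\int\log|q|$ under complex deformations of phase space. They showed that $d\arg q$ is integrable, that the functional is convex along imaginary Hamiltonian flows, and that its derivative is the integral above. Our contribution is to identify this derivative with an index. We write the local index as a trace against a graph projection, as in \cite{ENN}. It increases when $D$ is conjugated by the exponential of the quantised test function, which is the convexity of Kempf and Ness \cite{KN}. So it is bounded by a difference quotient of logarithms of determinants. Taken over a long interval, this quotient can be computed by a rough estimate of the type used by Hager and Sj\"ostrand \cite{HS}. No normal form or WKB construction is needed.

We compute only the term of order $h^{1-n}$, so the theorems quoted in the first paragraph are not special cases of ours. We do not treat zeros of infinite order. The condition of Theorem \ref{thm:B} is not sufficient: it holds whenever $q$ is real, and \cite{De2} contains non-solvable systems with real $q$.

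\paragraph{Structure of the paper.}
\begin{itemize}
\item Section \ref{sec:setting} defines the local index and the divisor, and states the results.
\item Section \ref{sec:div} proves uniform bounds on the variation of the argument of a symbol.
\item Section \ref{sec:ex} computes divisors and deduces explicit obstructions to solvability.
\item Section \ref{sec:proof} proves Theorems \ref{thm:A} and \ref{thm:B}.
\end{itemize}

\section{Local index and index formula}\label{sec:setting}
\paragraph{Setting.}
Let $M$ be a closed manifold of dimension $n$ with a smooth positive density, let $E,F$ be Hermitian bundles of the same rank $N$, and let $D:\Gamma(E)\to\Gamma(F)$ be a classical pseudodifferential operator. Composing $D$ on the right with an invertible elliptic operator with positive scalar symbol, we arrange that $D$ has order $0$. This affects neither solvability nor hypoellipticity. We put
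\[
q=\det\sigma(D),\qquad Z=q^{-1}(0)\subseteq T^*M\setminus0 .
\]
By a \emph{chart} we mean an open set $V\subseteq M$ with a diffeomorphism $V\simeq\R^n$ and unitary frames of $E$ and $F$. Over a chart $q$ is a function, and $L^2(\R^n,\C^N)$ is isometrically a direct summand of $L^2(M,E)$ and of $L^2(M,F)$. An open set $U$ is \emph{admissible} if it is relatively compact in $T^*V\setminus0$ for a chart $V$ and $q$ has no zero of infinite order in $U$. Integrals over phase space are taken with respect to $dx\,d\xi$, and
\[
H_fg=\{f,g\}=\partial_\xi f\cdot\partial_xg-\partial_xf\cdot\partial_\xi g .
\]

\paragraph{Local index.}
For a bounded operator $P$ and $\lambda>0$, let
\[
\Pi_\lambda(P)=(1+\lambda^{-2}P^*P)^{-1}.
\]
This is a smoothed projection onto the singular values of $P$ below $\lambda$. It tends strongly to the projection onto $\ker P$ as $\lambda\to0$. If $\chi\in C_c^\infty(T^*M\setminus0,\R)$ is supported over a chart, let $\Op_h(\chi)=\chi^w(x,hD_x)$ be its semiclassical Weyl quantisation, acting on $L^2(\R^n,\C^N)$ and extended by zero. For general $\chi$ we add up such operators using any fixed partition of unity on $M$. Fix any $\kappa\ge1$, as large as we like. The \emph{local index} is
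\begin{equation}\label{eq:ind}
\Ind_h(D,\chi)=\Tr\big(\Op_h(\chi)\Pi_{h^\kappa}(D)\big)-\Tr\big(\Op_h(\chi)\Pi_{h^\kappa}(D^*)\big).
\end{equation}
It counts, with weight $\chi$, the solutions of $Du=O(h^\kappa)$ minus those of $D^*u=O(h^\kappa)$.

\paragraph{Divisors.}
Let $U$ be admissible. For $g\in C^\infty(U,\C)$ let
\[
\theta_g=\Im(dg/g)=d\arg g,
\]
extended by $0$ on $g^{-1}(0)$. We will see that if $g_j\to q$ in $C^\infty(U)$, then on each compact set the forms $\theta_{g_j}$ are eventually bounded in $L^1$. Their weak limits are $1$-forms whose coefficients are Radon measures. Let $\Theta(q)$ be the weakly closed convex hull of all such limits. A \emph{divisor} of $q$ on $U$ is a distribution of the form
\[
\nu(\chi)=\frac1{2\pi}\int\theta(H_\chi),\qquad\theta\in\Theta(q).
\]
We write $\Div(q,U)$ for the set of divisors. They are supported in $Z$, and the set is unchanged if $q$ is multiplied by a non-vanishing smooth function.

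We call $Z$ \emph{thin} if its $(2n-1)$-dimensional Hausdorff measure is zero. In this case there is exactly one divisor,
\[
\dv(q)(\chi)=\frac1{2\pi}\int_{q\ne0}\{\chi,\arg q\},
\]
and it does not depend on the chart. All these assertions are proved in Section \ref{sec:div}. If $Z$ is a submanifold of codimension $2$, then $\dv(q)$ is the symplectic volume of $Z$ times the winding number of $q$ around $Z$, see \eqref{eq:codim2}.

\paragraph{Index formula.}
\begin{thmx}\label{thm:A}
\begin{enumerate}
\item Let $\Omega\subseteq T^*M\setminus0$ be an open set in which $q$ has no zero of infinite order and $Z$ is thin. Then for every $\chi\in C_c^\infty(\Omega,\R)$,
\[
\lim_{h\to0}\,(2\pi h)^{n-1}\Ind_h(D,\chi)=\dv(q)(\chi).
\]
\item Let $U$ be any admissible set, and quantise in its chart. Every sequence $h\to0$ has a subsequence along which $(2\pi h)^{n-1}\Ind_h(D,\cdot)$ converges in $\mathcal D'(U)$ to an element of $\Div(q,U)$.
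\end{enumerate}
\end{thmx}
A positive divisor forces the existence of many approximate solutions.
\begin{cor}\label{cor:count}
Let $U$ be admissible, with chart $V$. Let $\chi\in C_c^\infty(U,[0,1])$, and let $\psi\in C_c^\infty(T^*V\setminus0)$ be equal to $1$ near $\overline U$. For every $\kappa\ge1$ there is a subspace of $L^2(M,E)$ of dimension at least
\[
(2\pi h)^{1-n}\Big(\min_{\nu\in\Div(q,U)}\nu(\chi)-o(1)\Big)
\]
on which $\norm{Du}^2+\norm{u-\Op_h(\psi)u}^2\le h^{2\kappa}\norm u^2$.
\end{cor}

\paragraph{Solvability.}
As in \cite[Section 26.4]{Ho}, $D$ is \emph{solvable at} a compact set $K\subseteq M$ if, for every $f$ in a subspace of finite codimension of $\Gamma(F)$, there is a distribution $u$ with $Du=f$ near $K$. We call $D$ \emph{hypoelliptic} if every distribution $u$ on $M$ with $Du$ smooth is smooth. This is weaker than the usual local notion, and it holds for the operators of \cite{Mo}.
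\begin{thmx}\label{thm:B}
\begin{enumerate}
\item If $D$ is solvable at $K$, then $K$ has an open neighbourhood $M'$ such that $\Div(q,U)$ contains a non-negative measure for every admissible $U$ with $\overline U\subseteq T^*M'$.
\item If $D$ is hypoelliptic, then $\Div(q,U)$ contains a non-positive measure for every admissible $U$.
\end{enumerate}
\end{thmx}
Here are two explicit consequences. In a chart we write $w=(x_2,\dots,x_n,\xi_2,\dots,\xi_n)$.
\begin{cor}\label{cor:diff}
Let $D$ be a differential operator which is solvable at a point $x^0$, or hypoelliptic.
\begin{enumerate}
\item Suppose that near $\rho\in T^*_{x^0}M\setminus0$ the zeros of $q$ have finite order and $Z$ is thin. Then $\dv(q)=0$ near $\rho$. In particular, if $Z$ is a submanifold of codimension $2$ around which $q$ has non-zero winding number, then $Z$ is involutive near $\rho$.
\item Take a chart centred at $x^0$ with $q(x^0,dx_1)\ne0$. There are no integer $r$, $\delta_0>0$ and neighbourhood $B$ of a point $w^0=(0,\xi')$, $\xi'\ne0$, with the following property: for $0<x_1<\delta_0$ and $w\in B$, the polynomial $\xi_1\mapsto q(x_1,\xi_1,w)$ has more than $r$ roots with $\Im\xi_1>0$, while $\xi_1\mapsto q(-x_1,\xi_1,w)$ has at most $r$ roots with $\Im\xi_1\ge0$.
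\end{enumerate}
\end{cor}
Roots are counted with multiplicity. They may collide, and need not be differentiable.

\begin{ex}\label{ex:torus}
On $S^1\times S^1$ let
\[
D=\partial_x+A(x,y)\partial_y+B(x,y),
\]
with $A,B$ smooth complex $N\times N$ matrices. Suppose that $A(x,y)$ has no real eigenvalue unless $x$ belongs to a finite set. Let $x^0$ be in this set, and let $j$ be the increase in the number of eigenvalues with negative imaginary part as $x$ increases through $x^0$. Suppose $\chi$ equals $\beta(y,\eta)$ near $Z\cap\{x=x^0\}$, where $\beta\in C_c^\infty(T^*S^1\setminus0)$, and $\chi$ vanishes near the rest of $Z$. Then
\begin{equation}\label{eq:torus}
\lim_{h\to0}2\pi h\,\Ind_h(D,\chi)=j\int\beta(y,\eta)\sgn(\eta)\,dy\,d\eta .
\end{equation}
If $j\ne0$, then $D$ is not hypoelliptic and is not solvable at any point $(x^0,y)$, whatever $B$ and the Jordan structure of $A$ may be.
\end{ex}

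\section{The divisor of a symbol}\label{sec:div}
In this section $U\subseteq\R^{2n}$ is open and $q\in C^\infty(U)$ has no zero of infinite order. The integrability of $\theta_q$ is in \cite[Section 4]{MS}. We need bounds which are uniform near $q$ and have the sharp constant.

\begin{lem}\label{lem:line}
Suppose $s\mapsto q(\rho_0+sv)$ vanishes at $s=0$ to finite order $k\ge0$, and let $\delta>0$. There are a ball $W$ centred at $\rho_0$, a neighbourhood $\cN$ of $q$ in $C^\infty(U)$ and $C>0$ with the following property. If $g\in\cN$, $\rho\in W$, $I=\{s:\rho+sv\in W\}$ and $0<r\le1$, then
\[
\int_I|\theta_g(v)|(\rho+sv)\,ds\le k\pi+\delta,\qquad
\big|\{s\in I:|g(\rho+sv)|\le r\}\big|\le Cr^{1/(k+1)} .
\]
\end{lem}
\begin{proof}
Otherwise there is a sequence $g_j\to q$ such that $g_j$ violates one of the inequalities on a ball of radius at most $1/j$ with a constant $C\ge j$. After passing to a subsequence, $\norm{g_j-q}_{C^j}\le2^{-j^2}$ on a fixed ball around $\rho_0$. We put the sequence on a smooth curve, a device from \cite{KM}. Choose $\phi\in C_c^\infty(]3/4,3/2[)$ with $\phi(1)=1$. Then
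\[
G(\rho,z)=q(\rho)+\sum_j\phi(2^jz)(g_j-q)(\rho)
\]
is smooth and $G(\cdot,2^{-j})=g_j$. Take affine coordinates $(s,y)$ centred at $\rho_0$ with $v=\partial_s$. By the Malgrange preparation theorem \cite[Theorem 7.5.5]{Ho}, near the origin $G$ is a non-vanishing smooth function times a monic polynomial of degree $k$ in $s$. Hence for large $j$, on each segment $I$,
\[
g_j=e\prod_{l=1}^k(s-\lambda_l),\qquad\lambda_l\in\C,
\]
with $1/e$ and $\partial_se$ bounded independently of $j$ and of the segment. Since $\int_\R|\Im(s-\lambda_l)^{-1}|\,ds\le\pi$, the first quantity is at most $k\pi+O(1/j)$. If $k\ge1$ and $|g_j|\le r$, then $s$ is within $O(r^{1/k})$ of some $\lambda_l$. If $k=0$, then $|g_j|$ is bounded below. So both inequalities hold for large $j$, a contradiction.
\end{proof}

\begin{prop}\label{prop:div}
Let $K\subseteq U$ be compact. There are a neighbourhood $\cN$ of $q$, an exponent $\alpha\in\,]0,1]$ and $C>0$ such that for $g\in\cN$, $\rho\in K$ and all small $r>0$,
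\begin{equation}\label{eq:bounds}
\vol\big(K\cap\{|g|\le r\}\big)\le Cr^\alpha,\qquad\int_{B(\rho,r)}|\theta_g|\le Cr^{2n-1}.
\end{equation}
The set $\Div(q,U)$ is non-empty, convex and weakly compact, and $|\nu(\chi)|\le C\norm\chi_{C^1}$ for all $\nu\in\Div(q,U)$ and all $\chi$ supported in $K$. If $Z=q^{-1}(0)$ is thin, then $\Div(q,U)=\{\dv(q)\}$.
\end{prop}
\begin{proof}
At each point, the first non-zero term of the Taylor series of $q$ is non-zero on all vectors of some basis of $\R^{2n}$. Apply Lemma \ref{lem:line} to these vectors, use Fubini's theorem, and cover $K$ by finitely many of the balls obtained. This gives \eqref{eq:bounds}.

It follows that the elements of $\Theta(q)$ have uniformly bounded mass on compact sets, and that every sequence $g_j\to q$ has a subsequence along which $\theta_{g_j}$ converges weakly. This gives the second assertion.

If $Z$ is thin, cover $Z\cap K$ by finitely many open balls centred on it with $\sum r_i^{2n-1}$ arbitrarily small. On their union the $L^1$ norms of $\theta_{g_j}$ and $\theta_q$ are small by \eqref{eq:bounds}. On the rest of $K$, $\theta_{g_j}\to\theta_q$ uniformly. Hence $\Theta(q)=\{\theta_q\}$.
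\end{proof}

If $\theta$ is a smooth closed form, then $\int\theta(H_\chi)=0$. Indeed, by a partition of unity we may assume that $\theta$ is exact near $\supp\chi$, and $H_\chi$ is divergence free. Since every element of $\Theta(q)$ equals $\theta_q$ outside $Z$, divisors are supported in $Z$. Since $\theta_{eg}=\theta_e+\theta_g$ where $eg\neq0$, we have $\Div(eq,U)=\Div(q,U)$ for non-vanishing $e$. Clearly $\Div(\bar q,U)=-\Div(q,U)$.

\section{Examples of index computations}\label{sec:ex}
\paragraph{Codimension two.}
Suppose that locally $Z\subseteq\{u=v=0\}$, where $u,v$ are real and $du\wedge dv\ne0$. Let $z=u+iv$, and let $m$ be the winding number of $q$ along a small loop on which $z$ winds once. Then
\begin{equation}\label{eq:codim2}
\dv(q)=m\,\{v,u\}\,\delta(u)\delta(v).
\end{equation}
The measure $|\{v,u\}|\delta(u)\delta(v)$ is the restriction of $|\omega^{n-1}|/(n-1)!$ to $\{z=0\}$, where $\omega$ is the symplectic form. For $q=z$ the formula is in \cite{MS}.

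To prove it, let $\gamma$ be a $1$-form on $\C$ with $d\gamma=f\,du\wedge dv$. Integration by parts gives $\int(z^*\gamma)(H_\chi)=\int\chi\,f(z)\{v,u\}$. Approximating $d\arg$ by smooth forms in $L^1_{\rm loc}(\C)$ gives \eqref{eq:codim2} for $q=z$. In general $\theta_q=m\theta_z+dF$, with $F$ real and smooth outside $\{z=0\}$ and $dF$ locally integrable. We have to show that $\int H_\chi F=0$. By truncation and dominated convergence we may assume that $F$ is bounded and locally Lipschitz outside $\{z=0\}$. Take cut-offs $\zeta_\delta\to1$ which vanish near $\{z=0\}$ and satisfy $\int|d\zeta_\delta|=O(\delta)$. Then $\int\zeta_\delta H_\chi F=-\int FH_\chi\zeta_\delta\to0$.

\paragraph{Roots crossing the real axis.}
Let $q$ be a monic polynomial of degree $d$ in $\xi_1$ whose coefficients are smooth in $(x_1,w)$. Fix $\beta(w)\ge0$ smooth with compact support. Fix $\phi\in C_c^\infty(]-1,1[)$, equal to $1$ near $0$ and monotone on each half-line. Let $\gamma_R\in C_c^\infty(\R,[0,1])$ equal $1$ on $[-R,R]$, and put
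\[
\chi_{\delta,R}=\phi(x_1/\delta)\,\gamma_R(\xi_1)\,\beta(w).
\]
\begin{prop}\label{prop:roots}
Suppose that for $0<x_1\le\delta_1$ and $w\in\supp\beta$, the polynomial $q(x_1,\cdot,w)$ has at least $r_+$ roots with $\Im\xi_1>0$, and $q(-x_1,\cdot,w)$ has at most $r_-$ roots with $\Im\xi_1\ge0$. Let $R$ be large and let $U$ contain $[-\delta_1,\delta_1]\times\supp\gamma_R\times\supp\beta$. Then for $\delta\le\delta_1$ and all $\nu\in\Div(q,U)$,
\[
\nu(\chi_{\delta,R})\ge(r_+-r_-)\int\beta-\frac CR-C_R\,\delta ,
\]
where $C$ is independent of $R$, and both constants are independent of $\delta$ and $\nu$.
\end{prop}
\begin{proof}
It is enough to treat $\nu$ coming from a weak limit of $\theta_{g_j}$, with $g_j\to q$. We have
\begin{equation}\label{eq:three}
H_{\chi_{\delta,R}}=\phi\gamma_R'\beta\,\partial_{x_1}+\phi\gamma_RH_\beta-\delta^{-1}\phi'\gamma_R\beta\,\partial_{\xi_1}.
\end{equation}
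The first term is supported where $q\ne0$ and contributes $O_R(\delta)$. The second is tangent to the hyperplanes $x_1=\text{const}$, on which $q$ has no zero of infinite order. Lemma \ref{lem:line}, applied to vectors tangent to these hyperplanes, bounds its integral against $\theta_{g_j}$ over each of them uniformly. So it also contributes $O_R(\delta)$.

For the third term, let $I_j(x_1,w)=\int\gamma_R\,\theta_{g_j}(\partial_{\xi_1})\,d\xi_1$. These functions are uniformly bounded for large $j$ by Lemma \ref{lem:line}. Fix $(x_1,w)$, and let $n_+,n_0,n_-$ be the numbers of roots above, on and below the real axis. Then
\[
\int\gamma_R\,\theta_q(\partial_{\xi_1})\,d\xi_1=\pi(n_+-n_-)+O(1/R).
\]
Away from the real roots $\theta_{g_j}\to\theta_q$ uniformly. By Lemma \ref{lem:line}, a real root of multiplicity $k$ contributes at most $k\pi$ in absolute value in the limit. So, up to $O(1/R)$, every limit point of $I_j(x_1,w)$ lies between $2\pi n_+-\pi d$ and $2\pi(n_++n_0)-\pi d$. The function $-\delta^{-1}\phi'(x_1/\delta)$ is non-negative with integral $1$ on $x_1>0$, and non-positive with integral $-1$ on $x_1<0$. Fatou's lemma finishes the proof.
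\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:diff} from Theorem \ref{thm:B}]
Let $\iota(x,\xi)=(x,-\xi)$. For a differential operator, before its order is normalised, $q\circ\iota=\pm q$. Since $\iota$ reverses the symplectic form,
\[
\Div(q,\iota U)=-\iota_*\Div(q,U).
\]
Apply Theorem \ref{thm:B} to $U$ and $\iota U$. Under either hypothesis, $\Div(q,U)$ contains both a non-negative and a non-positive measure whenever $U$ is admissible and lies over a small neighbourhood of $x^0$. If $Z$ is thin, the two coincide, so $\dv(q)=0$. With \eqref{eq:codim2} this proves part 1.

In part 2, suppose such data exist, and divide $q$ by its leading coefficient in $\xi_1$. Take $\delta_1$ small, and $\beta$ of integral $1$ supported close to $w^0$. Choose $R$ large, then $U$, then $\delta$ small. Proposition \ref{prop:roots} gives $\nu(\chi_{\delta,R})\ge1/2$ for every divisor, so none is non-positive. This is a contradiction.
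\end{proof}

\paragraph{Return to $S^1\times S^1$.}
In Example \ref{ex:torus}, $q$ is a non-vanishing multiple of $\det(\xi+\eta A)$. The set $Z$ is a null subset of finitely many hypersurfaces $x=\text{const}$, so it is thin. The number of roots with $\Im\xi>0$ jumps by $j\sgn\eta$ at $x^0$. By linearity we may assume that $\beta\ge0$ has small support. Since $\dv(q)$ is supported in $Z$, we have $\dv(q)(\chi)=\dv(q)(\chi_{\delta,R})$ for large $R$ and small $\delta$. Apply Proposition \ref{prop:roots} to $q$ and to $\bar q$, and let $\delta\to0$, then $R\to\infty$. With Theorem \ref{thm:A} this gives \eqref{eq:torus}. The last assertion of the example follows from part 2 of Corollary \ref{cor:diff}, with the sign of $\eta$ chosen so that $j\eta>0$.

\paragraph{Principal type.}
We check that Theorem \ref{thm:B} gives back the Moyer--H\"ormander condition for the normal form $q=\xi_1+if(x_1,w)$, with $f$ real. Suppose $(\Psi)$ fails, so that $f(a,w)<0<f(b,w)$ for some $a<b$ and all $w$ in the support of a test function $\beta\ge0$ of integral $1$. Let
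\[
\chi_\delta=\zeta(x_1)\phi(\xi_1/\delta)\beta(w),
\]
where $\zeta\ge0$ equals $1$ on $[a,b]$ and is supported close to $[a,b]$. Fix $\theta\in\Theta(q)$ and split $H_{\chi_\delta}$ as in \eqref{eq:three}.

The $\partial_{\xi_1}$ term is supported where $f\ne0$ and contributes $O(\delta)$. The $\partial_{x_1}$ term is supported where $\xi_1\ne0$. Its contribution tends to $-2\pi$, because $\int\zeta\,\partial_{x_1}\arg q\,dx_1\to\pm\pi$ as $\xi_1\to0^\pm$. For the last term, let $v$ be a vector tangent to $\Sigma=\{\xi_1=0\}$ and let $\tau>0$. Lemma \ref{lem:line} applies everywhere to $v+\tau\partial_{\xi_1}$, with $k\le1$. By Fubini's theorem, the restriction of the measure $|\theta(v+\tau\partial_{\xi_1})|$ to $\Sigma$ is at most $4\tau$ times the area measure. Letting $\tau\to0$, we see that $\theta(v)$ vanishes on $\Sigma$. So the contribution of the $H_\beta$ term tends to $0$. Thus $\nu(\chi_\delta)\to-1$ for every divisor $\nu$, and none is non-negative.

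\section{Proof of the index formula}\label{sec:proof}
\paragraph{Convexity.}
Let $\norm\cdot_1$ and $\norm\cdot_2$ be the trace and Hilbert--Schmidt norms. If $Q_0,Q_1$ are bounded, positive and invertible, with $Q_1-Q_0$ of trace class, let
\[
L(Q_1,Q_0)=\log\det(Q_0^{-1/2}Q_1Q_0^{-1/2})\in\R .
\]
Recall that $L(Q_2,Q_0)=L(Q_2,Q_1)+L(Q_1,Q_0)$ and $\partial_sL(Q_s,Q_0)=\Tr(Q_s^{-1}\partial_sQ_s)$.

Let $A_\pm$ be self-adjoint trace class operators on Hilbert spaces $\cH_\pm$ with $\Tr A_+=\Tr A_-$, let $A=A_+\oplus A_-$, and let $\lambda>0$. For a bounded $P:\cH_+\to\cH_-$ put
\[
I(P)=\Tr\big(A_+\Pi_\lambda(P)\big)-\Tr\big(A_-\Pi_\lambda(P^*)\big).
\]
\begin{lem}\label{lem:convex}
Let $P_s$, $0\le s\le S$, be bounded operators such that $P_s-P_0$ is $C^1$ in trace norm and
\[
\partial_sP_s=A_-P_s-P_sA_++E_s,\qquad\norm{E_s}_1\le e .
\]
Then
\[
I(P_0)\le\frac1{2S}L(\lambda^2+P_S^*P_S,\lambda^2+P_0^*P_0)+(1+S\norm A)\frac e\lambda .
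\]
\end{lem}
\begin{proof}
We omit the index $s$. Define $T:\cH_+\to\cH_+\oplus\cH_-$ by $Tu=(\lambda u,Pu)$, and let $G=(T^*T)^{-1}=(\lambda^2+P^*P)^{-1}$. The orthogonal projection onto the range of $T$ is $\Gamma=TGT^*$. Its diagonal entries are $\lambda^2G=\Pi_\lambda(P)$ and $PGP^*=1-\Pi_\lambda(P^*)$. Hence
\[
I(P)=\Tr(A\Gamma)-\Tr A_- .
\]
We have $\partial_s\Gamma=X+X^*$ with $X=(1-\Gamma)(\partial_sT)GT^*$, and $\partial_sT=AT-TA_++(0,E)$. Since $(1-\Gamma)T=0$ and $\norm{GT^*}\le1/\lambda$, the operator $X$ differs from $(1-\Gamma)A\Gamma$ by at most $e/\lambda$ in trace norm. Therefore
\[
\partial_sI(P_s)\ge2\norm{(1-\Gamma)A\Gamma}_2^2-2\norm Ae/\lambda\ge-2\norm Ae/\lambda .
\]
On the other hand, using $GP^*P=1-\Pi_\lambda(P)$ and $\Tr A_+=\Tr A_-$,
\begin{align*}
\tfrac12\partial_sL(\lambda^2+P_s^*P_s,\lambda^2+P_0^*P_0)&=\Re\Tr(GP^*\partial_sP)=I(P_s)+\Re\Tr(GP^*E)\\
&\ge I(P_0)-(1+2s\norm A)e/\lambda .
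\end{align*}
Integrate from $0$ to $S$.
\end{proof}

\paragraph{Semiclassical setting.}
Write $b^w=b^w(x,hD_x)$. Let $\cH_\pm$ be Hilbert spaces containing $L^2(\R^n,\C^N)$ as a direct summand; operators on this summand are extended by zero. Let $U\subseteq\R^{2n}$ be open. We consider uniformly bounded operators $P=P(h):\cH_+\to\cH_-$ and symbols $a=a(h)$, bounded in $C_c^\infty(\R^{2n},M_N(\C))$, such that
\begin{equation}\label{eq:micro}
\norm{(P-a^w)\psi^w}+\norm{\psi^w(P-a^w)}=O(h^\infty)\quad\text{for all }\psi\in C_c^\infty(U).
\end{equation}
We assume that $\det a\to q$ in $C^\infty(U)$ as $h\to0$, where $q$ has no zero of infinite order. We take $\lambda=h^\kappa$ and $A_\pm=\chi^w$, and write $\Ind_h(P,\chi)$ for $I(P)$.

If $U$ is admissible, then $P=D$ satisfies these assumptions. Indeed, let $b$ be the full Weyl symbol of $D$ near the projection of $\overline U$, and take for $a$ the product of $b(x,\xi/h)$ with a cut-off equal to $1$ near $\overline U$ and supported in $\xi\ne0$. Then $a=\sigma(D)+O(h)$ on $U$, and \eqref{eq:micro} follows from pseudolocality, because $\overline U$ does not meet the zero section.

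We use the following facts from \cite[Chapters 7--9]{DiSj} and \cite[Chapter 4]{Zw}. Fix $\delta<1/2$, and let $S_\delta$ be the class of symbols with $\partial^\beta b=O(h^{-\delta|\beta|})$ for all $\beta$. Their quantisations are uniformly bounded and compose according to the Moyal expansion, whose $j$-th term lies in $h^{j(1-2\delta)}S_\delta$. If $b\in S_\delta$ is supported in a fixed compact set $K$, then
\[
\norm{b^w}_1=O(h^{-n}),\qquad\Tr b^w=(2\pi h)^{-n}\int\tr b .
\]
The product of such a $b^w$ with an operator of class $S_\delta$ is, up to $O(h^\infty)$ in trace norm, the quantisation of an asymptotic sum of the Moyal expansion supported in $K$. If $K\subseteq U$, inserting $\psi^w$ with $\psi=1$ near $K$ turns \eqref{eq:micro} into
\begin{equation}\label{eq:micro2}
\norm{(P-a^w)b^w}_1+\norm{b^w(P-a^w)}_1=O(h^\infty).
\end{equation}

\paragraph{Relative determinants.}
Fix a compact set $K\subseteq U$. Let $\alpha$ be the exponent in \eqref{eq:bounds} for a compact neighbourhood $K'\subseteq U$ of $K$. Put
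\[
\varepsilon=h^{1/20},\qquad\ell(z)=\frac1{\pi\varepsilon^2}\int_{|c|<\varepsilon}\log|z-c|\,d^2c\quad(z\in\C).
\]
The function $\ell$ equals $\log|z|$ for $|z|\ge\varepsilon$, and $\log\varepsilon+\frac12(|z|^2/\varepsilon^2-1)$ otherwise. It is $C^1$ with $|d\ell|\le1/\varepsilon$.

\begin{lem}\label{lem:det}
Let $a_0=a$ and $P_0=P$. Let $a_1$ be bounded in $C_c^\infty$, with $a_1-a_0$ supported in $K$ and $\det a_1\to q$ in $C^\infty(U)$. Put $P_1=P+(a_1-a_0)^w$ and $q_i=\det a_i$. Then
\[
\tfrac12(2\pi h)^nL(\lambda^2+P_1^*P_1,\lambda^2+P_0^*P_0)=\int_K\big(\ell(q_1)-\ell(q_0)\big)+O\big(\varepsilon^\alpha|\log h|\big).
\]
\end{lem}
\begin{proof}
\emph{Step 1: removing the small singular values.}
Take $\psi\in C_c^\infty(\operatorname{int}K',[0,1])$ equal to $1$ near $K$. Take $\phi\in C_c^\infty(\C,[0,1])$ equal to $1$ on $|z|\le1$ and supported in $|z|\le2$. Let
\[
r=\psi\cdot\big(\phi(q_0/\varepsilon)+\phi(q_1/\varepsilon)\big),\qquad
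R=(2\pi h)^{-n}\int r(\rho)\,|e_\rho\rangle\langle e_\rho|\,d\rho\otimes1_{\C^N},
\]
where the $e_\rho$ are the normalised Gaussian coherent states. Then $R\ge0$ is of trace class. Its Weyl symbol and the function $\rho\mapsto\langle Re_\rho,e_\rho\rangle$ are convolutions of $r$ with centred Gaussians of mass $1$ and width $O(h^{1/2})$.

If $Q\ge\lambda^2$, then $R^{1/2}Q^{-1}R^{1/2}\le\lambda^{-2}R$. Together with Jensen's inequality, used as in the Berezin--Lieb inequality, this gives
\[
0\le L(Q+R,Q)\le\Tr\log(1+\lambda^{-2}R)\le N(2\pi h)^{-n}\int\log\big(1+\lambda^{-2}\langle Re_\rho,e_\rho\rangle\big)\,d\rho .
\]
For small $h$, the $h^{1/3}$-neighbourhood of $\supp r$ lies in $K'\cap\{\min_i|q_i|\le3\varepsilon\}$. It has volume $O(\varepsilon^\alpha)$ by \eqref{eq:bounds}, and the integrand is $O(|\log h|)$ on it. The integral over its complement is $O(h^\infty)$. Hence
\[
L(Q+R,Q)=O(h^{-n}\varepsilon^\alpha|\log h|).
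\]
It therefore suffices to prove the formula for
\[
L(Q_1,Q_0)=\int_0^1\Tr(Q_s^{-1}\Delta)\,ds,
\]
where $\Delta=P_1^*P_1-P_0^*P_0$ and $Q_s=\lambda^2+R+P_0^*P_0+s\Delta\ge\lambda^2$.

\emph{Step 2: a parametrix on $K$.}
All estimates below are uniform in $s\in[0,1]$. Let
\[
m_s=r+(1-s)a_0^*a_0+s\,a_1^*a_1 .
\]
Near $K$, either $r\ge1$, or both $|q_i|>\varepsilon$, in which case $a_i^*a_i\ge c\,\varepsilon^2$ for some $c>0$. Thus $m_s\ge c\,\varepsilon^2$ near $K$. Since $\partial^\beta m_s=O(\varepsilon^{-|\beta|})$, we get $\partial^\beta m_s^{-1}=O(\varepsilon^{-2-3|\beta|})$ there.

Let $\mathcal A$ be the set of matrix symbols in $S_{3/20}$ supported in $K$. Multiplication by $m_s^{-1}$ maps $\mathcal A$ to $h^{-1/10}\mathcal A$. Write $\equiv$ for equality up to $O(h^\infty)$ in trace norm. We have $P_1-a_1^w=P-a^w$, $\lambda^2\le h^2$, and the Weyl symbol of $R$ lies in $r+h\varepsilon^{-2}S_{1/20}$. So \eqref{eq:micro2}, its adjoint and the composition formula give
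\begin{align*}
\Delta&\equiv f_0^w,&&f_0\in\partial_sm_s+h\mathcal A,\\
Q_sb^w&\equiv(m_sb-b')^w,&&b'\in h^{7/10}\mathcal A,\quad\text{for }b\in\mathcal A .
\end{align*}
Define inductively $b_j=m_s^{-1}f_j$ and $f_{j+1}$ by $Q_sb_j^w\equiv(f_j-f_{j+1})^w$. Then $f_j\in h^{3j/5}\mathcal A$ and $b_j\in h^{3j/5-1/10}\mathcal A$, and
\[
\Delta\equiv Q_s(b_0+\dots+b_{l-1})^w+f_l^w .
\]
Since $\norm{Q_s^{-1}}\le h^{-2\kappa}$, taking $l$ large gives
\[
(2\pi h)^n\Tr(Q_s^{-1}\Delta)=\int_K\tr(m_s^{-1}\partial_sm_s)+O(h^{1/2}).
\]

\emph{Step 3.} Integrating in $s$, we obtain
\[
(2\pi h)^nL(Q_1,Q_0)=\int_K(\log\det m_1-\log\det m_0)+O(h^{1/2}).
\]
On $K\setminus\supp r$ we have $\log\det m_i=2\ell(q_i)$. On $K\cap\supp r$, which has volume $O(\varepsilon^\alpha)$, both quantities are $O(|\log h|)$. Since $h^{1/2}\le\varepsilon^\alpha$, the lemma follows.
\end{proof}

\paragraph{Deformation.}
The error in $L$ allowed by Lemma \ref{lem:det} is much larger than $h^{1-n}$. It becomes harmless because we can apply Lemma \ref{lem:convex} with $S$ almost as large as $1/h$.

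\begin{prop}\label{prop:main}
In the semiclassical setting, for every $\chi\in C_c^\infty(U,\R)$, all limit points of $(2\pi h)^{n-1}\Ind_h(P,\chi)$ in $[-\infty,\infty]$ as $h\to0$ lie between $\min\nu(\chi)$ and $\max\nu(\chi)$, where $\nu$ runs over $\Div(q,U)$. Every sequence $h\to0$ has a subsequence along which $(2\pi h)^{n-1}\Ind_h(P,\cdot)$ converges to an element of $\Div(q,U)$.
\end{prop}
\begin{proof}
Let $K=\supp\chi$, let $\alpha$ be as above, and let $t_0=\varepsilon^{\alpha/2}$. Fix an integer $J$ with $t_0^J\le h^{n+\kappa+3}$. Truncating the Moyal expansion of the commutator gives a differential operator
\[
\mathcal L=-iH_\chi+O(h^2),
\]
with coefficients supported in $K$, such that $h^{-1}[\chi^w,b^w]-(\mathcal Lb)^w$ has trace norm $O(h^{J-n})$ for $b$ bounded in $C_c^\infty$. For $0\le t\le t_0$ put
\[
a^t=\sum_{j=0}^J\frac{t^j}{j!}\mathcal L^ja,\qquad q^t=\det a^t .
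\]
Then $a^t-a$ is supported in $K$, and $q^t\to q$ in $C^\infty(U)$ as $h\to0$, uniformly in $t$. Moreover
\begin{equation}\label{eq:flow}
\partial_ta^t=\mathcal La^t+O(t_0^J)\quad\text{in }C_c^\infty,\qquad\text{hence}\qquad\partial_tq^t=-iH_\chi q^t+O(h^2).
\end{equation}

Let $P_s=P+(a^{sh}-a)^w$ for $0\le s\le S=t_0/h$. By \eqref{eq:micro2} and \eqref{eq:flow}, the hypothesis of Lemma \ref{lem:convex} holds with $e=O(h^{\kappa+3})$. The error term in that lemma is then $O(h^2)$. Combining it with Lemma \ref{lem:det} for $a_1=a^{t_0}$, and using $\varepsilon^\alpha=t_0^2$, we get
\[
(2\pi h)^{n-1}\Ind_h(P,\chi)\le\frac1{2\pi t_0}\int_K\big(\ell(q^{t_0})-\ell(q^0)\big)+O(t_0|\log h|).
\]
By \eqref{eq:flow},
\[
\partial_t\ell(q^t)=\frac1{\pi\varepsilon^2}\int_{|c|<\varepsilon}\Re\frac{\partial_tq^t}{q^t-c}\,d^2c
=\frac1{\pi\varepsilon^2}\int_{|c|<\varepsilon}\theta_{q^t-c}(H_\chi)\,d^2c+O(h^2/\varepsilon).
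\]
So, up to $o(1)$, our upper bound is the average of $\frac1{2\pi}\int\theta_{q^t-c}(H_\chi)$ over $0\le t\le t_0$ and $|c|<\varepsilon$. For each $h$ we can therefore choose a function $g_h=q^t-c$ with
\[
(2\pi h)^{n-1}\Ind_h(P,\chi)\le\frac1{2\pi}\int\theta_{g_h}(H_\chi)+o(1).
\]
Since $g_h\to q$ in $C^\infty(U)$, every sequence $h\to0$ has a subsequence along which $\theta_{g_h}$ converges weakly to an element of $\Theta(q)$. This proves the upper bound. The lower bound follows by replacing $\chi$ with $-\chi$.

By Proposition \ref{prop:div}, it follows that $\limsup|(2\pi h)^{n-1}\Ind_h(P,\chi)|\le C_K\norm\chi_{C^1}$ for $\chi$ supported in any given compact set $K\subseteq U$. A diagonal argument on a countable dense set of test functions thus gives a subsequence which converges for every $\chi$. The limit is a linear form bounded above by $\max_\nu\nu(\chi)$. As $\Div(q,U)$ is convex and weakly compact, the limit belongs to it by the Hahn--Banach theorem.
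\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
Part 2 is Proposition \ref{prop:main} for $P=D$. In part 1, both sides are sums over the partition of unity, so we may assume that $\chi$ is supported in an admissible set $U\subseteq\Omega$. Then $\Div(q,U)=\{\dv(q)\}$ by Proposition \ref{prop:div}, and Proposition \ref{prop:main} applies again.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:count}]
Consider
\[
\tilde P=(D,1-\psi^w):L^2(M,E)\to L^2(M,F)\oplus L^2(M,E),
\]
where the distinguished summand $L^2(\R^n,\C^N)$ of the target is taken in $L^2(M,F)$. Since $\psi=1$ on $U$, the operator $\tilde P$ satisfies \eqref{eq:micro} with the same symbol as $D$. Let $d_h\in[0,\infty]$ be the rank of the spectral projection $\Pi$ of $\tilde P^*\tilde P$ for $[0,h^{2\kappa}]$. The required inequality holds on the range of $\Pi$.

We use $\lambda=h^{\kappa+n}$ in the local index of $\tilde P$, so that $\Pi_\lambda(\tilde P)\le\Pi+h^{2n}$. For $\phi\in C_c^\infty(U,\R)$, the operator $(\phi^2)^w$ differs from the non-negative operator $(\phi^w)^2$ by $O(h^{2-n})$ in trace norm, and $\norm{\phi^w}\le\sup|\phi|+o(1)$. Discarding the term with $\tilde P^*$, we get
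\begin{equation}\label{eq:count}
\Ind_h(\tilde P,\phi^2)\le\big(\sup\phi^2+o(1)\big)d_h+O(h^{2-n}).
\end{equation}
Every non-negative test function $\chi$ is the $C^1$ limit as $\delta\to0^+$ of the squares $(\chi+\delta)\zeta^2$, where $\zeta\in C_c^\infty(U,[0,1])$ equals $1$ on $\supp\chi$. The corollary follows from \eqref{eq:count} and Propositions \ref{prop:main} and \ref{prop:div}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}]
We keep the notation of the previous proof. Suppose that, for some $\kappa$, $d_h=0$ for all small $h$. By \eqref{eq:count}, a divisor obtained from Proposition \ref{prop:main} for $\tilde P$ is non-positive on squares, hence on all non-negative test functions. It is then a non-positive measure.

So if $\Div(q,U)$ contains no non-positive measure, then for every $\kappa$ there are unit vectors $u_h$, along a sequence $h\to0$, with $\norm{\tilde Pu_h}\le h^\kappa$. Put $v_h=\zeta\psi^wu_h$, where $\zeta\in C_c^\infty(V)$ equals $1$ near the projection of $\supp\psi$. These are smooth sections, and we can arrange that they are supported in any given neighbourhood of the projection of $\overline U$. We have $\norm{v_h-u_h}=O(h^\kappa)$ and $\norm{Dv_h}=O(h^\kappa)$. Since $\psi$ has compact support in $\xi\ne0$, $\norm{v_h}_{H^s}=O(h^{-s})$ for every $s\in\R$. By interpolation, for every $k\ge0$,
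\begin{equation}\label{eq:quasi}
\norm{v_h}_{H^{\pm k}}\ge c\,h^{\mp k},\qquad\norm{Dv_h}_{H^k}=O(h^{\kappa/2-k}),\qquad\langle f,v_h\rangle=O(h^\infty)\ \text{ for smooth }f .
\end{equation}

If $D$ is hypoelliptic, the open mapping theorem for the Fr\'echet space $\{v\in L^2:Dv\text{ smooth}\}=\Gamma(E)$ gives $k$ and $C$ such that
\[
\norm v_{H^1}\le C(\norm{Dv}_{H^k}+\norm v),\qquad v\in\Gamma(E).
\]
This contradicts \eqref{eq:quasi} for $\kappa>2k$, and proves part 2.

Now suppose $D$ is solvable at $K$. We follow H\"ormander's argument \cite[Section 26.4]{Ho}. Let $f_1,\dots,f_l$ span a complement of the subspace in the definition of solvability, and let $(M_j)$ be a decreasing basis of open neighbourhoods of $K$. The sets
\[
\Big\{f\in\Gamma(F):|\langle f,v\rangle|\le j\Big(\norm{D^*v}_{H^j}+\sum_i|\langle f_i,v\rangle|\Big)\text{ for all }v\in C_c^\infty(M_j,F)\Big\}
\]
are closed, convex and symmetric, and they cover $\Gamma(F)$. By Baire's theorem one of them is a neighbourhood of $0$. So there are $M'=M_j$, $k$ and $C$ such that
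\[
\norm v_{H^{-k}}\le C\Big(\norm{D^*v}_{H^k}+\sum_i|\langle f_i,v\rangle|\Big),\qquad v\in C_c^\infty(M',F).
\]
If $\overline U\subseteq T^*M'$, this is incompatible with \eqref{eq:quasi} for the operator $D^*$ and $\kappa>4k$. The determinant of $\sigma(D^*)$ is $\bar q$. Hence $\Div(\bar q,U)=-\Div(q,U)$ contains a non-positive measure, which proves part 1.
\end{proof}

\end{document}
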